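\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\NN}{\mathbb N}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}\newcommand{\XX}{\mathcal X}
\newcommand{\pp}{\mathfrak p}\newcommand{\fa}{\mathfrak a}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf ON THE PARTITION REGULARITY OF $\bf ax^2+by^2=cz^2$\\ IN TWO OF ITS VARIABLES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
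\end{center}

\centerline{\bf Abstract}
\noindent
We determine all $a,b,c\in\ZZ\setminus\{0\}$ for which every finite coloring of $\NN$ admits a solution of $ax^2+by^2=cz^2$ with $x$ and $y$ distinct and of the same color. This happens if and only if, for every prime $p$, one of $\frac ac,\frac bc,\frac{a+b}c$ is a square in $\QQ_p$. In that case $x$ and $y$ can be found in any set of positive multiplicative density. In particular we prove a conjecture of Frantzikinakis, Klurman and Moreira, whose remaining cases were known only under an Elliott-type conjecture for two irreducible binary quadratic forms. For example, $x^2+y^2=2z^2$ is partition regular with respect to each pair of its variables. We avoid the Elliott conjecture by constructing averages along which a correlation of two quadratic forms reduces to a bilinear estimate for one form. The reduction rests on a minor arc estimate for rational points of a conic.

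\section{Introduction}

An equation is \emph{partition regular} if every finite coloring of $\NN$ admits a monochromatic solution. By Rado's theorem \cite{Rado}, if $a,b,c\in\NN$ then $ax+by=cz$ is partition regular exactly when $c\in\{a,b,a+b\}$. Such an $(a,b,c)$ is called a \emph{Rado triple}. Complete answers are known for few nonlinear families. Farhangi and Magner \cite{FM} showed that the behavior of $ax+by=cwz^n$ is largely decided by whether one of $\frac ac,\frac bc,\frac{a+b}c$ is an $n$th power. They point to the Pythagorean equation as a measure of how far we are from a general theory. Here we study the family containing it,
\begin{equation}\label{Main}
ax^2+by^2=cz^2,
\end{equation}
and we will meet the same three numbers.

Diagonal equations in many variables obey Rado's criterion \cite{CLP}. The same is expected of Equation \eqref{Main} (see \cite{Survey}), and the case $x^2+y^2=2z^2$ goes back to Gyarmati and Ruzsa \cite{GR}. There are results for two colors \cite{HKM,Leng} and for colorings that come from multiplicative functions \cite{FKM1,FMo,AM}. For arbitrary colorings, progress has centered on the following notions.

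\begin{definition}
Equation \eqref{Main} is \emph{partition regular with respect to $x,y$} if every finite coloring of $\NN$ admits a solution in $\NN$ with $x,y$ distinct and of the same color. It is \emph{density regular with respect to $x,y$} if there is a solution in $\NN$ with distinct $x,y\in E$ whenever $E\subseteq\NN$ has positive upper density along a F\o lner sequence of $(\NN,\cdot)$.
\end{definition}

\begin{conjecture}[Frantzikinakis, Klurman and Moreira \cite{FKM2}]\label{PairConj}
If one of $\frac ac,\frac bc,\frac{a+b}c$ is a square in $\QQ$, possibly $0$, then Equation \eqref{Main} is partition regular with respect to $x,y$.
\end{conjecture}

The first cases are due to Frantzikinakis and Host \cite{FH}. Frantzikinakis, Klurman and Moreira settled the Pythagorean equation \cite{FKM1}, and then all cases in which $\frac ac$ or $\frac bc$ is a square \cite{FKM2}. See \cite{DFKS} for analogues over imaginary quadratic rings. In these cases $x$ or $y$ is parametrized by a product of linear forms. In every other case $x$ and $y$ are parametrized by irreducible quadratic forms $P_1$ and $P_2$. The argument of \cite{FKM2} then needs cancellation in $\sum_{m,n\le N}\chi(P_1(m,n))\overline{\chi(P_2(m,n))}$ for multiplicative functions $\chi$, which is an open case of the Elliott conjecture. For this reason the question was open for every pair of variables of $x^2+y^2=2z^2$ \cite[Section 2]{Survey}. Our main result is an unconditional and complete classification.

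\begin{theorem}\label{MainResult}
For $a,b,c\in\ZZ\setminus\{0\}$ the following are equivalent.
\begin{enumerate}[(i)]
\item Equation \eqref{Main} is partition regular with respect to $x,y$.
\item Equation \eqref{Main} is density regular with respect to $x,y$.
\item For every prime $p$, one of $\frac ac,\frac bc,\frac{a+b}c$ is a square in $\QQ_p$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{RadoCor}
Conjecture \ref{PairConj} is true. If $(a,b,c)$ is a Rado triple, then Equation \eqref{Main} is density regular with respect to each pair of its variables.
\end{corollary}

It is suggested in \cite{FKM2} that the hypothesis of Conjecture \ref{PairConj} might also be necessary. It is not. For $x^2+17y^2=34z^2$ the three numbers are $34,2,17$ up to squares. Now $17$ is a square in $\QQ_2$, $2$ is a square in $\QQ_{17}$, and one of the three is a quadratic residue modulo every other prime. So (iii) holds.

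Theorem \ref{MainResult} comes from a statement about binary forms. Let $\mathcal M$ be the compact group of completely multiplicative functions from $\NN$ to the unit circle. We extend each $\chi\in\mathcal M$ to an even character of $\QQ^*$ and put $\chi(0)=0$.

\begin{theorem}\label{Forms}
Let $P_1,P_2\in\ZZ[m,n]$ be irreducible, nonproportional quadratic forms. Suppose that $P_1P_2(P_1-P_2)$ has a nontrivial zero over $\RR$ and over every $\QQ_p$. Then for every finite Borel measure $\sigma$ on $\mathcal M$ and every $\epsilon>0$ there are infinitely many pairwise nonproportional $v\in\ZZ^2$ with
\[
\operatorname{Re}\int\chi(P_1(v))\overline{\chi(P_2(v))}\,d\sigma(\chi)\ge\sigma(\{1\})-\epsilon .
\]
\end{theorem}

To prove Theorem \ref{Forms} we write $P_i(m,n)=N(m+n\omega_i)$ and average over $v=s\cdot(m+n\omega_2)$, where $P_1(s)$ divides $n$. Both $P_1(v)$ and $P_2(v)$ then factor, and the correlation becomes a convolution in $m$. We arrange that each $n$ admits $\ell$ choices of $s$. The Cauchy--Schwarz inequality, used much as it is for Kikuchi matrices \cite{WEM}, then leaves an exponential sum over the points $s/\bar s$ of a conic. For a suitable random $s$ this sum is small off major arcs. On the major arcs only one of the two forms needs to be estimated. We do that by a bilinear argument in the tradition of K\'atai \cite{Katai} and of Fouvry and Iwaniec \cite{FI}. For pretentious $\chi$ we adapt the concentration estimates and the ``$Q$-trick'' of \cite{FKM1,FKM2}.

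The paper is organized as follows. Section \ref{Prelim} collects the results that we quote and states the minor arc estimate, which can be used as a black box. Section \ref{Deduction} deduces Theorem \ref{MainResult} from Theorem \ref{Forms}. Section \ref{NT} contains the estimates for one form. Sections \ref{Reduction} and \ref{Pretentious} prove Theorem \ref{Forms}. Section \ref{Conclusion} discusses what remains open, and Section \ref{Special} proves the minor arc estimate.

\section{Preliminaries}\label{Prelim}

Let $\omega$ be a quadratic algebraic integer, $K=\QQ(\omega)$, $\OO=\ZZ[\omega]$ and $V=K\otimes\RR$. We identify $m+n\omega$ with $(m,n)$. We write $\bar y$ for the conjugate of $y\in V$, $Ny=y\bar y$ for its norm, and $|y|$ for the larger absolute value of its two complex images. Put
\[
\ang{m+n\omega}=n,\qquad u(z)=z/\bar z,\qquad \Ball(C)=\{y\in V:|y|\le C\},\qquad e(t)=e^{2\pi it}.
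\]
The lattice $\OO$ is self-dual for the pairing $\ang{yy'}$. A \emph{$W$-prime} is an element of $1+W\OO$ whose norm is a rational prime not dividing the discriminant of $\OO$.

The constant in $\lesssim$ depends only on the quadratic forms involved. The constants in $\ll$ and $O(\cdot)$ may depend on all fixed parameters. We use the following known results.

\begin{enumerate}[(F1)]
\item (\cite[Section 10.2]{FH}) Let $E\subseteq\NN$ have upper density $\delta>0$ along a multiplicative F\o lner sequence. There is a finite measure $\sigma$ on $\mathcal M$ with $\sigma(\{1\})\ge\delta^2$ such that, along a subsequence, $\{k:kx,ky\in E\}$ has density $\int\chi(x)\overline{\chi(y)}\,d\sigma$ for all $x,y\in\NN$.

\item (Hecke \cite{Hecke}) Let $\mathcal C$ be a bounded arc in the identity component of $\{y\in V:Ny=1\}$. The number of $W$-primes $\pi$ with $N\pi\le B$ and $u(\pi)\in\mathcal C$ is asymptotic to $c_W|\mathcal C|B/\log B$, where $c_W>0$ and $|\mathcal C|$ is Haar measure. A nontrivial unitary Hecke character $\Xi$ of a number field has $\sum_\pp|\Xi(\pp)-1|^2/N\pp=\infty$.

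\item (Hal\'asz's theorem for ideals, see \cite{LR}) Let $f$ be completely multiplicative on the ideals of $K$, with $|f|\le1$. If $\sum_\pp(1-\operatorname{Re}f(\pp)N\pp^{-it})/N\pp=\infty$ for all real $t$, then $\sum_{N\fa\le x}f(\fa)=o(x)$.

\item (Upper bound sieve \cite{HR}) Let $q,Y\le H^{1/4}$. In an interval of length $H$, a residue class modulo $q$ contains $\lesssim H/(\varphi(q)\log Y)$ integers with no prime factor below $Y$. For $q\le B^{1/10}$, a class modulo $q\OO$ contains $\ll B/(\varphi(q)^2\log B)$ elements $\alpha$ with $|\alpha|\ll\sqrt B$ whose norm is a prime in $[B,2B]$.

\item (Large sieve \cite[Chapter 7]{IK}) If $(a_x)$ is supported on an interval of length $H$, then $\sum_\beta|\sum_xa_xe(\beta x)|^2\lesssim(H+Q^2)\sum_x|a_x|^2$, where $\beta$ runs over the elements of $\QQ/\ZZ$ of order at most $Q$.
\end{enumerate}
We also use the elementary fact that a sublattice of $\ZZ^2$ of index $q$ has $\lesssim1+|\mathcal B|/q$ primitive vectors of $\ZZ^2$ in a box $\mathcal B$ centered at the origin.

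Finally, we need random elements $w\in\OO$ for which the law of $u(w)$ has a small Fourier transform off major arcs.

\begin{theorem}\label{SpecialMeasure}
Let $W\in\NN$ and $\vartheta,\eta\in(0,\frac1{10})$. There are $A,J_0,C\in\NN$, a finite set $\Lambda\subset K^*$, and a finite set $\mathcal R$ of at least $1/\eta$ $W$-primes with distinct norms, for which the following holds. For arbitrarily large $Y$ there is a finitely supported random pair $(M,w')\in\NN\times(1+W\OO)$ with these properties.
\begin{enumerate}[(i)]
\item $M$ is squarefree, its prime factors are less than $Y$, and
\[
M\le Y^{75A},\qquad\sum_{p\mid M}\frac1p\le\eta,\qquad\sum_qq^{1/12}\,\PP(q\mid M)^2\le C .
\]
\item $Nw'\mid M$ and $|u(w')-1|\le\vartheta$. Given $M$, the element $w'$ is the product of a uniform element of $\mathcal R$ and an independent random element of $\OO$.
\item Let $J\ge J_0$. Fix $M$, and fix an $A\times J$ array of $W$-primes $\pi$ with distinct norms in $[Y,Y^2]$ and $|u(\pi)-1|\le\vartheta/A$. Independently in each row, choose uniformly among the $J$ entries and their conjugates. Let $w$ be the product of $w'$ and these $A$ choices. If $y\in V$ and $|\EE\,e(\ang{yu(w)})|\ge\eta$, then
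\[
\lambda y\in G\OO+\Ball(2)
\]
for some $\lambda\in\Lambda$ and some product $G$ of the norms of at least $(1-\eta)AJ$ entries.
\end{enumerate}
\end{theorem}

The proof is independent of Sections \ref{Deduction}--\ref{Conclusion} and is deferred to Section \ref{Special}.

\section{On the Partition Regularity of $ax^2+by^2=cz^2$ with Respect to $x,y$}\label{Deduction}

\begin{proof}[Proof of Theorem \ref{MainResult}, assuming Theorem \ref{Forms}]
Some color class has positive upper density, so (ii) implies (i).

Suppose that (iii) fails at $p$. The $\QQ_p$-points of the conic \eqref{Main} form a compact set on which $x/y\in\PP^1(\QQ_p)$ avoids $0$, $1$ and $\infty$. So for large $B$ the ratio $x/y$ never lies in $p^{B\ZZ}(1+p^B\ZZ_p)$. This subgroup has finite index in $\QQ_p^*$. Coloring $\NN$ by its cosets, in the manner of Rado, shows that (i) fails.

Now assume (iii). If $\frac ac$ or $\frac bc$ is a rational square, then (ii) is proved in \cite{FKM2} (see also \cite[Section 2]{Survey}). So assume that neither is. It is shown in \cite[Section 4]{FM} that if three rationals and their product are all nonsquares, then the three are nonresidues modulo some prime. Hence one of $\frac ac,\frac bc,\frac{a+b}c$ or their product is a rational square, and so one of the three is a square in $\RR$.

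Thus over each completion of $\QQ$ the conic has a point with $y=0$, $x=0$ or $x=y$. By the Hasse--Minkowski theorem it has a rational point. It is therefore parametrized by integral quadratic forms, $(x:y:z)=(P_1:P_2:P_0)$. The forms $P_1,P_2$ are nonproportional, and they are irreducible because no rational point has $xy=0$. Apply Theorem \ref{Forms} to the measure given by (F1). Discarding finitely many directions, we find $v$ with $P_0(v)\neq0$ and $|P_1(v)|\neq|P_2(v)|$, and $k\in\NN$ with $k|P_1(v)|,k|P_2(v)|\in E$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{RadoCor}]
The first claim and the case of the pair $x,y$ are immediate. For the pair $x,z$, write the equation as $cz^2-ax^2=by^2$. For a Rado triple, either $\frac cb=1$ or $\frac{c-a}b\in\{0,1\}$. The pair $y,z$ is symmetric.
\end{proof}

\section{Number Theoretic Results}\label{NT}

In this section we fix $\OO$ and $\chi\in\mathcal M$, and we write $\psi(z)=\chi(Nz)$.

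\begin{definition}
We call $\chi$ \emph{$K$-pretentious} if there is a unitary Hecke character $\xi$ of $\QQ$, that is, a Dirichlet character times $p^{it}$, with $\sum_{p\text{ split in }K}|\chi(p)-\xi(p)|^2/p<\infty$.
\end{definition}

\begin{lemma}\label{Aperiodic}
Suppose that $\chi$ is not $K$-pretentious. For every square $\mathcal B\subset V$ and every class modulo $q\OO$, the sum of $\psi(z)$ over the $z\in X\mathcal B$ in that class is $o(X^2)$.
\end{lemma}

\begin{proof}
Suppose that $\sum_\pp|\chi(N\pp)-\Xi(\pp)|^2/N\pp<\infty$ for a unitary Hecke character $\Xi$ of $K$. The same holds for the Galois conjugate of $\Xi$, so $\Xi$ is Galois invariant by (F2). By Hilbert's Theorem 90 for idele classes, $\Xi=\xi\circ N$, and $\chi$ is $K$-pretentious. Therefore (F3) gives $\sum_{N\fa\le x}\chi(N\fa)\Xi(\fa)=o(x)$ for every $\Xi$.

The passage to squares is standard. Up to a set of arbitrarily small density, our class is a finite union of classes with the following property: $(z)=\mathfrak d\fa$ with $\mathfrak d$ fixed, $\fa$ runs over the integral ideals of a ray class, and $\fa$ determines $z$ up to a finite index group $U$ of units. Approximate $1_{\mathcal B}$ by a smooth compactly supported function on $V^*$ and sum it over $U$. The group $V^*/U$ is the product of $\RR_{>0}$ and a compact group. Fourier expansion on the compact factor leaves sums of $\chi(N\fa)\Xi(\fa)$ against smooth functions of $N\fa/X^2$, and these are $o(X^2)$.
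\end{proof}

Let $0<\eta<\frac1{1000}$. For each rational prime that is the norm of a $1$-prime $\alpha$ with $|u(\alpha)-1|\le\frac12$, fix one such $\alpha$. Let $\mathcal A$ consist of those $\alpha$ whose norm lies in a dyadic interval $[B,2B)\subseteq[X^{30\eta},X^{1/20}]$. Put
\[
\Omega(z)=\#\{\alpha\in\mathcal A:\alpha\mid z\},\qquad L=\sum_{\alpha\in\mathcal A}\frac1{N\alpha}.
\]
By (F2), $L\gtrsim\log(1/\eta)$ for large $X$. For fixed $n$, the condition $\alpha\mid m+n\omega$ selects one class of $m$ modulo $N\alpha$. Let $m$ be uniform in a progression of fixed modulus and length $\gg X$. Then, uniformly in $n\in\ZZ$, we have the Tur\'an--Kubilius bound
\begin{equation}\label{TK}
\EE\,|\Omega(m,n)/L-1|^2\le1/L+o(1).
\end{equation}

The next theorem gives cancellation in $\psi\Omega$ along progressions in $m$, for most $n$ in a sparse set. We call a random positive integer $d$, depending on $X$, \emph{diffuse} if for some fixed $c>0$,
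\begin{equation}\label{Diffuse}
\sum_qq^c\,\PP(q\mid d)^2\ll1 .
\end{equation}

\begin{theorem}\label{TypeII}
Suppose that $\chi$ is not $K$-pretentious. Fix $C\ge1$, $0<\gamma<\frac1{100}$, and a compactly supported Riemann integrable function $\Phi$ on $\RR$. Let $Y=X^\gamma$. Let $(\tau,d)$ be a random pair of positive integers such that $\tau\mid d$, $d\le X^{10\eta}$ and $d$ is diffuse. Put $\varrho(n)=\tau\log Y$ if $|n|\le CX$ and $n/\tau$ is an integer with no prime factor below $Y$, and $\varrho(n)=0$ otherwise. For each $(\tau,d)$ let $F(m,n)$ be $d$-periodic in $m$, with $|F(m,n)|\le\varrho(n)$. Then
\[
\EE\sum_{m,n}\psi(m,n)\,\Omega(m,n)\,\Phi(m/X)F(m,n)=o(X^2).
\]
\end{theorem}

\begin{proof}
For $q\le X^{1/10}$ and an interval $I$ of length at least $X^{9/10}$, (F4) gives
\begin{equation}\label{Majorant}
\sum_{n\in I,\ n\equiv a\,(q)}\varrho(n)\ll|I|\,\frac{\gcd(\tau,q)}{\varphi(q)}\,1_{\gcd(\tau,q)\mid a}.
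\end{equation}
Since also $\Omega\ll1$ in our range, we may assume that $\Phi$ is Lipschitz. We abbreviate $\Phi(m/X)F(m,n)$ to $\Phi F$. Fix one of the intervals $[B,2B)$. Let $\alpha$ be uniform in the corresponding part of $\mathcal A$ and independent of $(\tau,d)$, and put
\[
H(v)=\EE\,\chi(N\alpha)\,(\Phi F)(\alpha v).
\]
This function is supported on $|v|\ll X/\sqrt B$. There are $\asymp B/\log B$ choices of $\alpha$, and $\sum_B1/\log B\ll1$. So it suffices to prove that $\sum_v\psi(v)H(v)=o(X^2/B)$ uniformly in $B$.

Let $T$ and $q_0$ be large constants, and cut $[-CX,CX]$ into $T$ equal intervals $I$. For $\mathbf x=(\theta,\beta)\in(\QQ/\ZZ)^2$ define
\[
\widehat F_I(\mathbf x)=\frac1{|I|}\sum_{n\in I}\EE_mF(m,n)e(-\theta m-\beta n),
\]
where $\EE_m$ is the mean over a period. For $n\in I$ let $F^\flat(m,n)=\sum_{q_0\mathbf x=0}\widehat F_I(\mathbf x)e(\theta m+\beta n)$. Thus $F^\flat$ is the average of $F$ over classes modulo $q_0$ in each strip. Define $H^\flat$ from $F^\flat$. Approximating by small squares and using Lemma \ref{Aperiodic}, we get $\sum_v\psi(v)H^\flat(v)=o(X^2/B)$.

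Let primes denote independent copies. We have $BX^{-2}\sum_v|H-H^\flat|^2\le\EE|\mathcal J|$, where
\[
\mathcal J=\frac B{X^2}\sum_v\big(\Phi(F-F^\flat)\big)(\alpha v)\,\overline{\big(\Phi(F'-F'^\flat)\big)(\alpha'v)} .
\]
By Cauchy--Schwarz, it remains to make $\limsup\EE|\mathcal J|$ arbitrarily small by the choice of $T$ and $q_0$. The event $\alpha=\alpha'$ contributes $\ll X^{20\eta}(\log X)^3/B=o(1)$, and we discard it. Write $\alpha\bar\alpha'=\Gamma+\Delta\omega$. Then $0<|\Delta|\ll B$, and $\Delta$ is coprime to $N\alpha\,N\alpha'$.

\emph{Step 1: the distribution of $\Delta$.} Given $\alpha'$, the condition $q\mid\Delta$ puts $\alpha$ in a lattice of index $q$. Using (F4) for $q\le B^{1/10}$, and counting primitive vectors for larger $q$, we get
\begin{equation}\label{DeltaDiv}
\PP(q\mid\Delta)\ll_\epsilon q^{-1+\epsilon}.
\end{equation}
By (F2), $\PP(|\Delta|\le B/Z)\ll1/Z+o(1)$. Call an outcome \emph{regular} if each of
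\[
\frac B{|\Delta|},\quad\gcd(d,d'),\quad\gcd(dd',\Delta),\quad\frac d{\varphi(d)},\quad\frac{d'}{\varphi(d')},\quad\frac{|\Delta|}{\varphi(|\Delta|)}
\]
is at most $Z$. By \eqref{Diffuse} and \eqref{DeltaDiv}, the upper limit of the probability of an irregular outcome tends to $0$ as $Z\to\infty$. They also give, for some $c'>0$,
\begin{equation}\label{Rare}
\PP(q\mid d'\Delta)\ll q^{-c'}.
\end{equation}

\emph{Step 2: irregular outcomes.} Write $\alpha v=(m,n)$ and $\alpha'v=(m',n')$. The map $v\mapsto(n,n')$ is a bijection onto a lattice $\{n'\equiv\lambda n\bmod\Delta\}$ with $\lambda$ a unit. Given $n$, the condition $|m|\ll X$ confines $n'$ to an interval of length $\ll|\Delta|X/B$.

The function $|F^\flat|$ is bounded by the average of $\varrho$ over classes modulo $q_0$ in each $I$. The mean of this average over a class modulo $q$ is asymptotic to the mean of $\varrho$ over a class modulo $\gcd(q,q_0)$. So it satisfies \eqref{Majorant} with $\gcd(\tau,q_0)$ in place of $\tau$, and for large $X$ the constant is independent of $q_0$ and $T$. Applying \eqref{Majorant} first in $n'$ and then in $n$ gives
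\begin{equation}\label{Crude}
|\mathcal J|\ll\Big(\frac{|\Delta|}{\varphi(|\Delta|)}\Big)^2\gcd(\tau,\tau',\Delta).
\end{equation}
By \eqref{DeltaDiv}, all moments of the first factor are bounded. By \eqref{Diffuse} and \eqref{DeltaDiv}, so is the moment of order $1+c/2$ of the second. Hence irregular outcomes contribute an arbitrarily small amount once $Z$ is large, whatever $q_0$ and $T$ are.

\emph{Step 3: regular outcomes.} Now $\Phi(m/X)\overline{\Phi(m'/X)}$ is an $O(Z)$-Lipschitz function of $(n/X,n'/X)$. As in Step 2, replacing it by a constant on each $I\times I'$ costs $O_Z(1/T)$. Put $q_1=q_0|\Delta|dd'$, which is at most $X^{1/10}$ and is coprime to $N\alpha\,N\alpha'$. The lattice condition, $m\bmod d$ and $m'\bmod d'$ depend only on $(n,n')\bmod q_1$. So we may average $n\in I$ and $n'\in I'$ over their classes modulo $q_1$ and apply Parseval's identity to $v\bmod q_1$. This gives
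\begin{equation}\label{Matched}
|\mathcal J|\ll_Z\frac1T+\frac1{T^2}\sum_{I,I'}\ \sum_{q_1\mathbf x=0,\ q_0\mathbf x\neq0}|\widehat F_I(\mathbf x)|\,|\widehat{F'}_{I'}(\mathbf x')|+o(1).
\end{equation}
Here $\mathbf x'=(\theta',\beta')$ is the $q_1$-torsion point with $\mathbf x\cdot\alpha v=\mathbf x'\cdot\alpha'v$ for all $v$. The map $\mathbf x\mapsto\mathbf x'$ is a group automorphism.

A nonzero term has $d\theta=0=d'\theta'$. Taking $v=\bar\alpha'$ gives $d'(\Gamma\theta+\Delta\beta)=0$. This has two consequences. First, the order of $d\beta$, which we call the \emph{level} of $\mathbf x$, divides $d'\Delta$. Second, at most $\gcd(\tau,d'\Delta)\le Z^2$ nonzero terms share a value of $(\theta,\tau\beta)$. Both $\widehat F_I(\mathbf x)$ and the level depend only on this value. Let $U_I(q)$ be the sum of $|\widehat F_I|^2$ over the values of level $q$. We claim that
\begin{equation}\label{Mass}
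\sum_{q\le Q}U_I(q)\ll\frac d{\varphi(d)}\log2Q\qquad(Q\le X^{1/10}).
\end{equation}

To see this, write $\widehat F_I(\theta,\beta)=|I|^{-1}S_\theta(\tau\beta)$ with $S_\theta(t)=\sum_xa_\theta(x)e(-tx)$, where $n=\tau x$. By (F4), $\sum_{\theta,x}|a_\theta(x)|^2\ll\tau|I|\log Y$. For squarefree $h<Y$, every $x$ that occurs is coprime to $h$, so $\sum_{(a,h)=1}S_\theta(t+a/h)=\mu(h)S_\theta(t)$. Therefore
\[
|S_\theta(t)|^2/\varphi(h)\le\sum_{(a,h)=1}|S_\theta(t+a/h)|^2 .
\]
Sum this over the $t=\tau\beta$ of level at most $Q$ and over the squarefree $h<Y$ coprime to $d\,Q!$. For these $h$ we have $\sum_h1/\varphi(h)\gtrsim\varphi(d)\log Y/(d\log2Q)$. The points $t+a/h$ are distinct and have order at most $X^{1/5}$, so (F5) gives \eqref{Mass}.

Take $Z,Q\in\NN$ and $q_0=Z!\,Q!$. If $\mathbf x$ and $\mathbf x'$ both have level at most $Q$, then their common order divides $\gcd(d,d')Q!$, so they do not occur in \eqref{Matched}. The terms in which $\mathbf x$ has level greater than $Q$ contribute at most
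\[
Z^2\Big(\sum_{q\mid d'\Delta,\ q>Q}U_I(q)\Big)^{1/2}\Big(\sum_{q\mid d\Delta}U'_{I'}(q)\Big)^{1/2}.
\]
Since $d'\Delta$ is independent of $F$, and $d\Delta$ of $F'$, \eqref{Rare} and \eqref{Mass} show that the expectation of this over regular outcomes is $\ll_ZQ^{-c'/4}$. The remaining terms are symmetric. We finish by choosing $Z$ large, and then $Q$ and $T$.
\end{proof}

We also need a concentration estimate like those of \cite{FKM1,FKM2}.

\begin{lemma}\label{Concentration}
Let $r$ exceed the primes dividing the discriminant of $\OO$. Let $g\in\mathcal M$ have $g(p)=1$ for $p\le r$ and $\mathbb D^2:=\sum_{p\text{ split}}|g(p)-1|^2/p<\infty$. For large $H$, let $z\in\OO\setminus\{0\}$ be random, with $|Nz|\le H^{2+10\eta}$. Suppose that the following hold for prime ideals $\pp,\mathfrak q$ of degree one.
\begin{enumerate}[(a)]
\item If their norms are distinct and lie in $(r,H^{1/10}]$, then $\PP(\fa\mid z)=1/N\fa+O(H^{-1/2})$ for $\fa\in\{\pp,\pp^2,\pp\mathfrak q\}$.
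\item If $H^{1/10}<N\pp\le H^{2-10\eta}$, then $\PP(\pp\mid z\text{ and $z$ is primitive})\ll1/N\pp$.
\end{enumerate}
Then there is a number $c_H$ of modulus $1$ with
\[
\EE|g(Nz)-c_H|\lesssim\PP(z\text{ is not primitive})+\frac1r+\mathbb D+\frac1{\log(1/\eta)}+o(1).
\]
\end{lemma}

\begin{proof}
If $z$ is primitive, then all prime factors of $Nz$ beyond $r$ are split. If one of them exceeds $H^{2-10\eta}$, then none lies in $(H^{20\eta},H^{1/10}]$. By (a) and Chebyshev's inequality this has probability $\lesssim1/\log(1/\eta)$. The other primes beyond $H^{1/10}$ have bounded multiplicity. By (b) their expected effect on $g(Nz)$ is $\ll\sum|g(p)-1|/p$, summed over split $p\in(H^{1/10},H^2]$, and this is $o(1)$. With probability $1-O(1/r)$, no $\pp^2$ with $r<N\pp\le H^{1/10}$ divides $z$. What remains is $\exp(i\sum_{\pp\mid z}\arg g(N\pp))$, over degree one $\pp$ of norm at most $H^{1/10}$. By (a), this sum has variance $\lesssim\mathbb D^2+o(1)$.
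\end{proof}

\section{Reduction to One Quadratic Form}\label{Reduction}

We begin the proof of Theorem \ref{Forms}. After scaling $n$ and removing the leading coefficients, the ratio of the two forms becomes $\kappa R$, where
\[
\kappa\in\QQ^*,\qquad R=P_1/P_2,\qquad P_i(m,n)=N(m+n\omega_i),\qquad P_1\neq P_2 ,
\]
and $\omega_1,\omega_2$ are quadratic integers. Let $\OO_i=\ZZ[\omega_i]$ and $K_i=\QQ(\omega_i)$. Products of vectors, $u$ and $\ang\cdot$ refer to $\OO_2$. Let $\iota(m+n\omega_2)=m+n\omega_1$.

\begin{lemma}\label{Algebra}
There is an integral quadratic form $P_3$ such that for all nonzero $s\in\OO_2$,
\begin{equation}\label{Factor}
R\big(s(m+n\omega_2)\big)=R(s)\,\frac{P_1\big(m+nP_3(s)/P_1(s),\ n/R(s)\big)}{P_2(m,n)} .
\end{equation}
Moreover, there are $\kappa_0\in\QQ^*$ and a function $h$ such that
\begin{equation}\label{Det}
\frac{P_3(s)P_1(s')-P_3(s')P_1(s)}{P_2(s)P_2(s')}=\kappa_0\ang{u(s)\overline{u(s')}}+h(s)-h(s').
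\end{equation}
\end{lemma}

\begin{proof}
The $\omega_1$-coordinate of $\iota(s\omega_2)\overline{\iota(s)}$ is the determinant of multiplication by $s$, which is $P_2(s)$. So we may define $P_3$ by
\[
\iota(s\omega_2)\overline{\iota(s)}=P_3(s)+P_2(s)\omega_1 .
\]
Factoring $\iota(s)$ out of $m\iota(s)+n\iota(s\omega_2)$ and taking norms gives \eqref{Factor}.

If $P_3$ were a rational combination of $P_1$ and $P_2$, then the linear form $\overline{\iota(s)}$ would divide $P_2(s)$, forcing $P_1=P_2$. So $P_1,P_2,P_3$ are linearly independent. The coordinates of $s^2$ together with $P_2(s)$ also form a basis of the binary quadratic forms, and $u(s)=s^2/P_2(s)$. Hence $(P_1/P_2,P_3/P_2)$ is an invertible affine function of $u(s)$. The left side of \eqref{Det} is the determinant of two such vectors, and \eqref{Det} follows.
\end{proof}

\subsection{The random vector}

We construct a random $v\in\ZZ^2$ that depends on three parameters $r,j,Y$ and not on $\chi$. We will let $Y\to\infty$, then $j\to\infty$, then $r\to\infty$. The symbol $o(1)$ refers to $Y\to\infty$. Take $r$ larger than the primes occurring in $2\kappa$, in the two discriminants, and in the resultant of $P_1$ and $P_2$. Put $\eta=1/r$ and $\ell=\lfloor\sqrt r\rfloor$.

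Call a place $\nu$ of $\QQ$ \emph{isotropic} if $P_1P_2$ has a nontrivial zero over $\QQ_\nu$. For each $\nu\in\mathcal S:=\{\infty\}\cup\{p\le r\}$ we choose a finitely supported random vector $\mathbf e_\nu\in\QQ_\nu^2$ of length $1$.

If $\nu$ is not isotropic, the hypothesis of Theorem \ref{Forms} gives a fixed $\mathbf e_\nu$ with $\kappa R(\mathbf e_\nu)=1$. If $\nu$ is isotropic, then $\kappa R$ or its reciprocal has a simple zero, and so takes all sufficiently small values. We make its value at $\mathbf e_\nu$ uniform in
\[
\{p^ia:j\le i<2j,\ 0<a<p^j,\ p\nmid a\}\qquad\text{or}\qquad\{\pm\exp(-i/j):j^2\le i<2j^2\},
\]
according as $\nu=p$ or $\nu=\infty$. For isotropic $\nu$ and every nontrivial continuous unitary character $\lambda$ of $\QQ_\nu^*$, we then have
\begin{equation}\label{QTrick}
\EE\,\lambda(\kappa R(\mathbf e_\nu))\to0\qquad(j\to\infty).
\end{equation}

Let $W$ be a power of $\prod_{p\le r}p$ so high that changing $\mathbf e_p$ modulo $W$ changes $P_1$ and $P_2$ by factors in $1+p^j\ZZ_p$. Let $\vartheta<1/j$ be so small that changing $\mathbf e_\infty$ by $\lesssim\vartheta$ changes $P_1$ and $P_2$ by factors within $1/j$ of $1$. Apply Theorem \ref{SpecialMeasure} to $\OO_2$, $W$, $\vartheta$ and $\eta$. Let $J$ and $T$ be large in terms of all of these choices, and let $Y$ run through the values that the theorem provides. Put
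\[
S=Y^{77A/\eta},\qquad X=Y^{(1+2\eta)AJ}.
\]
We make the following random choices.
\begin{enumerate}[(1)]
\item Choose $M$. Independently, fill an $A\times J$ array with independent $W$-primes $\pi$ with $|u(\pi)-1|\le\vartheta/A$ and $N\pi\in[Y,Y^{1+\eta}]$, each chosen with probability proportional to $1/N\pi$.
\item Given these, let $w_1,\dots,w_\ell$ be independent copies of the element $w$ of Theorem \ref{SpecialMeasure}(iii).
\item Independently for each $i\le\ell$, draw independent copies of the $\mathbf e_\nu$. Then choose $t_i\in\ZZ^2$ uniformly subject to $t_i\equiv\mathbf e_p\pmod{W\ZZ_p^2}$ for $p\le r$ and $\|t_i/S-\mathbf e_\infty\|_\infty\le\vartheta$. Put $s_i=t_iw_i$.
\item Let $n_*=WM^\ell\prod_\pi N\pi\prod_i|P_2(t_i)|$, where $\pi$ runs over the array. Choose an integer $k$ uniformly in $[X/n_*,2X/n_*]$ and put $n_0=kn_*$.
\item Choose $m$ uniformly in $\II=\{m\in(TX,2TX]:m\equiv1\bmod W\}$.
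\end{enumerate}
We have $Nw_i\le Y^{77A}=S^\eta$, and $Y\le k\le2Y^{2\eta AJ}$ because $J$ is large. Define
\[
n=n_0\prod_{i\le\ell}R(s_i),\qquad n_i=\frac n{R(s_i)},\qquad b_i=\frac{nP_3(s_i)}{P_1(s_i)},\qquad v=s_1(m+n\omega_2).
\]
The key feature is that $n_0$ does not depend on the $w_i$, and so $n_i$ does not depend on $w_i$.

Let $\GG$ be the event that the norms in the array are distinct and that no position is used by two of the $w_i$. Then $\PP(\GG)\ge1-\ell^2A/J-o(1)\ge\frac12$. On $\GG$ the product $\prod_iP_2(s_i)$ divides $n_*/W$, so $n,n_i,b_i\in W\ZZ$. We have $|n|,|n_i|\asymp X$, and $|n|,|b_i|\le\vartheta TX$ because $T$ is large. So $v\equiv t_1\bmod W$, and the directions of $v$ and $t_1$ differ by $\lesssim\vartheta$. Therefore, with $\mathbf e_\nu$ the vectors drawn for $t_1$,
\begin{equation}\label{Local}
R(v)/R(\mathbf e_\nu)\to1\text{ in }\QQ_\nu\text{ uniformly as }j\to\infty\qquad(\nu\in\mathcal S).
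\end{equation}
We will study
\[
I(\chi)=\EE\big[\chi(\kappa R(v))\mid\GG\big].
\]

Fix a set $\XX$ of at least $(1-\eta)AJ$ positions of the array. Let $G_\XX$ be the product of the norms in these positions. Let $x$ be the product of the norms in those positions of $\XX$ that no $w_i$ uses. Let $\mathcal D$ denote all of the random data except $k$, $m$, and the entries that make up $x$. The numbers $n$, $n_i$ and $b_i$ are $kx$ times integers determined by $\mathcal D$. By (F2) and the choice of $k$,
\begin{equation}\label{Density}
\PP(x=x_0,\ k=k_0,\ \GG\mid\mathcal D)\ll\frac1{x_0k_0}.
\end{equation}
Since $J$ is large, we also have
\begin{equation}\label{Small}
d_\XX:=\frac{n_0}x\prod_{l\le\ell}|P_1(s_l)P_2(s_l)|\le X^{6\eta}.
\end{equation}

We record one more fact. On $\GG$, let $p>r$ and let $\pp$ be a prime of $K_1$ above $p$. Then
\begin{equation}\label{Nonzero}
t\mapsto\iota(tw_i)\bmod\pp\quad\text{is not the zero map.}
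\end{equation}
This is clear if $p\nmid Nw_i$. Otherwise, since $Nw_i$ is squarefree, multiplication by $w_i$ modulo $p$ has as its image a line on which $P_2$ vanishes. The form $P_1$ does not vanish on this line, because $p$ does not divide the resultant.

\subsection{Functions that are not pretentious}

\begin{theorem}\label{Cancellation}
If $\chi$ fails to be $K_1$-pretentious or fails to be $K_2$-pretentious, then
\[
|I(\chi)|\lesssim(\log r)^{-1/2}+1/j+o(1).
\]
\end{theorem}

\begin{proof}
Let $\psi_i,\Omega_i,L_i$ be the objects of Section \ref{NT} for $\OO_i$. Put
\[
f_i(m)=1_\II(m)\,\frac{\psi_1\Omega_1}{L_1}(m,n_i),\qquad g(m)=1_\II(m)\,\frac{\psi_2\Omega_2}{L_2}(m,n),
\]
and write $\widehat f(\theta)=\sum_mf(m)e(-m\theta)$. By \eqref{TK}, $\|f_i\|_2^2,\|g\|_2^2\lesssim|\II|$. By symmetry we may replace $s_1$ in the definition of $v$ by $s_i$ and average over $i$. Using \eqref{Factor}, \eqref{TK} and Parseval's identity, we get
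\begin{equation}\label{Circle}
|I(\chi)|\lesssim\frac1{|\II|}\left|\EE\,1_\GG\int_0^1\frac1\ell\sum_{i\le\ell}\chi(R(s_i))\,e(b_i\theta)\widehat f_i(\theta)\,\overline{\widehat g(\theta)}\,d\theta\right|+\vartheta+(\log r)^{-1/2}+o(1).
\end{equation}

Let $D\in\NN$ and $C_1$ be constants chosen below. Let $\mathfrak M_i$ be the set of $\theta$ within $C_1/X$ of $d_{i,\XX}^{-1}\ZZ$ for some $\XX$, where
\[
d_{i,\XX}=D\,|P_2(t_i)|\,\frac{n_0}{G_\XX}\prod_{l\neq i}|P_1(s_l)P_2(s_l)| .
\]
Let $\phi_i$ be the restriction of $\widehat f_i$ to the complement of $\mathfrak M_i$. It does not depend on $w_i$.

\emph{Minor arcs.} We claim that
\begin{equation}\label{Minor}
\EE\,1_\GG\int_0^1\Big|\frac1\ell\sum_i\chi(R(s_i))\,e(b_i\theta)\phi_i(\theta)\Big|^2d\theta\lesssim\Big(\frac1\ell+\eta^{1/2}\Big)|\II| .
\end{equation}
The diagonal terms give $|\II|/\ell$. Fix $i\neq i'$ and $\theta\in[0,1)$. Let $z\in\mathcal R$ be the factor of $w_{i'}$ given by Theorem \ref{SpecialMeasure}(ii), and condition on everything except $w_i$ and $z$. We may assume that $\GG$ is still possible.

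Now $\phi_i(\theta)$ is a function of $z$ alone, and $1_\GG\phi_{i'}(\theta)$ is a function of $w_i$ alone. The number $n'=n/(R(s_i)R(s_{i'}))$ is fixed, and $|n'|\asymp X$. The difference $b_i-b_{i'}$ is $n'$ times the left side of \eqref{Det} at $(s_i,s_{i'})$. So the term $(i,i')$ has the form
\[
\EE\,F_1(w_i)F_2(z)\,e\big(\ang{y\,u(w_i)\overline{u(z)}}\big),\qquad y=\theta n'\kappa_0u(z_*),\quad z_*=t_i\,\overline{s_{i'}/z}.
\]
Here $z_*\in\OO_2$ is fixed, $|F_1|=1_\GG|\phi_{i'}(\theta)|$ and $|F_2|=|\phi_i(\theta)|$. By Cauchy--Schwarz in $w_i$, its absolute value is at most
\begin{equation}\label{Pair}
\|F_1\|_2\|F_2\|_2\Big(\frac1{|\mathcal R|}+\max_{z\neq z'}\Big|\EE\,e\Big(\big\langle y\,\overline{(u(z)-u(z'))}\,u(w_i)\big\rangle\Big)\Big|\Big)^{1/2}.
\end{equation}

Suppose that the maximum is at least $\eta$. By Theorem \ref{SpecialMeasure}(iii), we have $\lambda'\theta n'u(z_*)\in G_\XX\OO_2+\Ball(2)$ for some $\XX$, and for some $\lambda'$ in a finite subset of $K_2^*$ that does not depend on $Y$. Choose $D$ so that $D/\lambda'\in\OO_2$ for all such $\lambda'$. Since $|u(z_*)^{-1}|\ll1$, dividing by $\lambda'u(z_*)$ and taking first coordinates gives
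\[
\theta\in\frac{G_\XX}{D\,Nz_*\,n'}\,\ZZ+O(1/X).
\]
For every value of $z$, the number $d_{i,\XX}$ is an integer multiple of $D\,Nz_*\,n'/G_\XX$. So if $C_1$ is large, then $\theta\in\mathfrak M_i$ for every $z$, and $F_2=0$. In all cases, then, \eqref{Pair} is at most $(2\eta)^{1/2}\|F_1\|_2\|F_2\|_2$. Integrating in $\theta$ proves \eqref{Minor}. By Cauchy--Schwarz, the $\phi_i$ contribute $\lesssim r^{-1/4}$ to \eqref{Circle}.

\emph{Major arcs.} There are $O(1)$ sets $\XX$, and $d_{i,\XX}$ divides $d:=Dd_\XX$. Let $f=f_i$ if $\chi$ is not $K_1$-pretentious, and let $f=g$ otherwise. By Cauchy--Schwarz and dominated convergence, it suffices to show for each fixed $\XX$ and $\zeta\in[-C_1,C_1]$ that
\[
\EE\,1_\GG\sum_{a\bmod d}\Big|\widehat f\Big(\frac ad+\frac\zeta X\Big)\Big|^2=o(X^2).
\]
The sum over $a$ is $O(X^2)$ since $f\ll1$. More precisely, by Parseval's identity modulo $d$ it is
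\begin{equation}\label{Energy}
\ll X\sum_{a\bmod d}\Big|\sum_{m\equiv a\,(d)}f(m)e(-\zeta m/X)\Big| .
\end{equation}
Let $\tau$ be $|n_i|/x$ or $|n|/x$, respectively. Then $\tau\mid d$ and $W\mid d$, and $(\tau,d)$ is determined by $\mathcal D$ and $k$. We have $\tau x\asymp X$, and $x$ has no prime factor below $Y$. So the right side of \eqref{Density} is
\[
\ll\frac1{k_0\log Y}\cdot\frac{\tau\log Y}X .
\]
We may therefore replace $k$ by an integer in $[1,2Y^{2\eta AJ}]$ that is independent of $\mathcal D$ and has probability proportional to $1/k$, and sum over the second coordinate with weight $\varrho/X$. The bound \eqref{Small} persists. Removing the absolute values in \eqref{Energy} introduces a bounded $d$-periodic function of $m$, which also absorbs the condition $m\equiv1\bmod W$. Theorem \ref{TypeII}, with $\Phi(t)=1_{(T,2T]}(t)e(-\zeta t)$, now gives the bound $o(X^2)$, provided that $d$ is diffuse.

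It remains to check this. A random integer is diffuse exactly when its greatest common divisor with an independent copy has a bounded moment of some positive order. By Cauchy--Schwarz in \eqref{Diffuse}, the same holds for the greatest common divisor of any two independent diffuse integers. By H\"older's inequality, any product of boundedly many diffuse integers is diffuse, whether or not they are independent.

Now $d$ divides a bounded power of the product of a constant, $k$, $M$, boundedly many of the $N\pi$, and the integers $|P_2(t_l)|$ and $|P_1(s_l)|$. The integers $k$ and $N\pi$ are clearly diffuse, and $M$ is diffuse by Theorem \ref{SpecialMeasure}(i). Given $w_l$, each remaining integer $P$ is a quadratic form in $t_l$, of size $Y^{O(1)}$. Its valuations at $p\le r$ are bounded, and by \eqref{Nonzero} the form is nonzero modulo every $p>r$. Diagonalizing it shows that a proportion at most $2p^{-\lceil i/2\rceil}$ of vectors have $p^i\mid P$. So the terms $q\le S^{1/2}$ of \eqref{Diffuse} have a bounded sum for small $c$. A larger $q$ has a prime factor beyond $S^{1/4}$ or a divisor in $[S^{1/4},S^{1/2}]$, and hence $\PP(q\mid P)\ll S^{-1/9}$. By the divisor bound these terms contribute $o(1)$ for small $c$.
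\end{proof}

\section{The Pretentious Case}\label{Pretentious}

\begin{theorem}\label{Positivity}
If $\chi$ is both $K_1$-pretentious and $K_2$-pretentious, then
\begin{equation}\label{Liminf}
\liminf_{r\to\infty}\ \liminf_{j\to\infty}\ \liminf_{Y\to\infty}\ \operatorname{Re}I(\chi)\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\xi_1,\xi_2$ be the two Hecke characters of $\QQ$. By (F2), $\xi_1\bar\xi_2$ is trivial on norms from $K_1K_2$. By class field theory it is a product of powers of the quadratic characters of $K_1$ and $K_2$. The quadratic character of $K_i$ equals $1$ at the primes split in $K_i$, so we may assume that $\xi_1=\xi_2=\xi$. Let $\xi_\nu$ be its local components, and put $\lambda_\infty=\bar\xi_\infty$ and $\lambda_p(y)=\chi(p)^{v_p(y)}\bar\xi_p(y)$. Since $\xi$ is trivial on $\QQ^*$,
\[
\chi(y)=\prod_\nu\lambda_\nu(y)\qquad(y\in\QQ^*).
\]
Take $r$ larger than the conductor of $\xi$. Then $\prod_{p>r}\lambda_p$ is the function $g\in\mathcal M$ with $g(p)=\chi(p)\bar\xi(p)$ for $p>r$ and $g(p)=1$ for $p\le r$.

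Suppose first that $\lambda_\nu$ is trivial at every isotropic place. If $p>r$ is not isotropic, then $\kappa R(v)$ is a $p$-adic unit. If $\nu\in\mathcal S$ is not isotropic, then $\kappa R(v)\to1$ in $\QQ_\nu$ by \eqref{Local}. So $I(\chi)\to1$ as $j\to\infty$.

Suppose now that $\lambda_\nu$ is nontrivial at some isotropic place, which lies in $\mathcal S$ for large $r$. By \eqref{Factor},
\[
g(\kappa R(v))=\bar g(Nw_1)\cdot\bar g(P_2(t_1))\cdot g(P_1(s_1))\cdot g(P_1(m+b_1,n_1))\cdot\bar g(P_2(m,n)).
\]
We apply Lemma \ref{Concentration}, conditionally on $\GG$, to each of the last four factors.

For $z=t_1$ and $z=\iota(s_1)$ we take $H=S$ and use the randomness of $t_1$. Condition (a) follows from \eqref{Nonzero} and equidistribution in residue classes. Condition (b) follows by counting primitive $t_1$ in a lattice of index $N\pp$. The probability that $z$ is not primitive is $\lesssim1/r+\EE\sum_{p\mid Nw_1}1/p+o(1)\lesssim1/r+o(1)$.

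For $z=(m+b_1,n_1)$ and $z=(m,n)$ we take $H=X$. Condition (a) follows from the randomness of $m$. For (b), let $\XX$ be the whole array and condition on $\mathcal D$. Then $z$ is an integral linear image of $(m,kx)$, and $\pp\mid z$ puts this vector in a lattice of index $N\pp$. The vector lies in a box of area $\asymp XX'$, where $X'\asymp kx$ is determined by $\mathcal D$ and $X'\ge X^{1-6\eta}$. An integer of size $O(X)$ has $O(1)$ divisors free of primes below $Y$. So by \eqref{Density} each value of the vector has probability $\ll1/(XX')$, and counting primitive vectors gives (b). Finally, $m\equiv1\bmod W$. Each of $k$, $P_1(s_i)$, $P_2(t_i)$ is divisible by a given $p>r$ with probability $\lesssim1/p+O(1/S)$, and $\sum_{p\mid M}1/p\le\eta$. So the probability that $z$ is not primitive is $\lesssim\ell/r+o(1)$.

Hence $g(\kappa R(v))$ differs in mean from a constant multiple of $\bar g(Nw_1)$ by at most $\epsilon_r+o(1)$, where $\epsilon_r\to0$ is independent of $j$. Given $\GG$, the vectors $\mathbf e_\nu$ drawn for $t_1$ are independent of each other and of $w_1$. By \eqref{Local},
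\[
\limsup_{j\to\infty}\ \limsup_{Y\to\infty}|I(\chi)|\le\epsilon_r+\limsup_{j\to\infty}\prod_{\nu\in\mathcal S}\big|\EE\,\lambda_\nu(\kappa R(\mathbf e_\nu))\big| .
\]
The last term is $0$ by \eqref{QTrick}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Forms}]
By Theorems \ref{Cancellation} and \ref{Positivity}, \eqref{Liminf} holds for every $\chi\in\mathcal M$. The functions $I$ are continuous and bounded by $1$, and $I(1)=1$. Three applications of Fatou's lemma give $r$ and $j$ with
\[
\liminf_{Y\to\infty}\ \EE\Big[\operatorname{Re}\int\chi(\kappa R(v))\,d\sigma(\chi)\ \Big|\ \GG\Big]\ge\sigma(\{1\})-\epsilon/2 .
\]
Given everything but $m$, distinct values of $m$ give distinct directions of $v$. So any finite set of directions has probability $o(1)$, and the theorem follows.
\end{proof}

\section{Conjectures and Concluding Remarks}\label{Conclusion}

Our argument starts from the spectral representation (F1), which sees only two variables at a time. So it does not settle the following conjecture, although Corollary \ref{RadoCor} proves each of its two-variable consequences.

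\begin{conjecture}[see \cite{Survey}]
If $(a,b,c)$ is a Rado triple, then every finite coloring of $\NN$ admits a monochromatic solution of Equation \eqref{Main} in distinct integers.
\end{conjecture}

\begin{remark}
We have not proved the Elliott conjecture for two quadratic forms, since our random vector lives on a thin set. We do obtain a weak form of it. The proof of Theorem \ref{Cancellation} works for any fixed $\mathbf e_\nu$ with $P_1P_2(\mathbf e_\nu)\neq0$, and the Liouville function $\lambda$ is never $K$-pretentious. So for any two nonproportional irreducible binary quadratic forms, $\lambda(|P_1(v)P_2(v)|)$ takes each sign for infinitely many primitive $v$.
\end{remark}

The coloring used in Section \ref{Deduction}, together with its real analogue, shows that the local hypothesis of Theorem \ref{Forms} is necessary. That hypothesis makes sense in every degree, whereas Lemma \ref{Algebra} is special to degree two.

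\begin{question}
Does Theorem \ref{Forms} hold for coprime squarefree binary forms of any common degree?
\end{question}

\section{The Existence of Special Measures}\label{Special}

We now prove Theorem \ref{SpecialMeasure}. Lemma \ref{Seed} shows that a large Fourier coefficient forces a weak concentration near a sparse lattice. It is a finitary relative of Host's entropy argument \cite{Host}. Lemma \ref{Lift} transfers such concentration to a much sparser lattice, and we iterate it. For a random $w$ we write $\widehat w(y)=\EE\,e(\ang{yu(w)})$.

Put $\delta=\eta/2$ and $c=\frac1{500}$, and let $B$ be large. By (F2) there are sets $\mathcal P$ and $\mathcal Q$ of $W$-primes with $|u-1|\le\vartheta/10$ and with distinct norms in $[B,2B]$ and $[B^{1-c},2B^{1-c}]$ respectively, such that $|\mathcal P|\asymp B/\log B$ and $|\mathcal Q|\asymp B^{1-c}/\log B$. Put $h=\lceil\delta|\mathcal P|/4\rceil$ and $\Pi=B^h$. Let $\mathcal R$ be a finite set of at least $\Pi$ further $W$-primes with distinct norms and $|u-1|\le\vartheta/10$, and let
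\[
\Lambda=\{u(z)-u(z'):z,z'\in\mathcal R,\ z\neq z'\}.
\]
Let $w_0$ be the product of independent uniform elements of $\mathcal P$, $\mathcal Q$ and $\mathcal R$.

\begin{lemma}\label{Seed}
Let $\zeta\in V$ be random, with $\PP(|\widehat{w_0}(\zeta)|\ge\delta)\ge\delta$. Then there are $\lambda\in\Lambda$ and $g\in\OO$ with $Ng\ge\Pi$ such that
\[
\PP\big(\lambda\zeta\in g\OO+\Ball(1)\big)\ge\Pi^{-1/100}.
\]
\end{lemma}

\begin{proof}
Let $Q=\prod_{z\in\mathcal Q}Nz$ and $S(y)=\EE_{z\in\mathcal Q}\,e(\ang{yu(z)})$. Then $\log Q\ll B^{1-c}$, and $S$ is $Q\OO$-periodic and $O(1)$-Lipschitz. Call $y$ \emph{biased} if $|\EE_{\pi\in\mathcal P}S(yu(\pi))|\ge\delta/2$. In that case $|S(yu(\pi))|\ge\delta/4$ for at least $h$ primes $\pi$.

Fix a sufficiently fine net of $O(Q^2)$ points in a fundamental domain of $Q\OO$. Write a biased $y$ as $y_0+Q\rho+\tau$, with $y_0$ in the net, $\rho\in\OO$, and $|\tau|\le\frac12$ so small that
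\begin{equation}\label{Bias}
|S((y_0+Q\rho)u(\pi))|\ge\delta/8
\end{equation}
for $h$ primes $\pi$. Let $g$ be the product of the conjugates of these primes. Call $(y_0,g,\rho\bmod g)$ the \emph{signature} of $y$. Two points with the same signature differ by an element of $g\OO+\Ball(1)$.

We count signatures. The characters $\rho\mapsto e(\ang{\rho Qu(z)u(\pi)})$ of $\OO/\bar\pi\OO$, for $z\in\mathcal Q$, are distinct. Indeed, if two of them agreed, then $\bar\pi$ would divide $z\bar z'-\bar zz'=\ang{z\bar z'}(\omega-\bar\omega)$, whereas $0<|\ang{z\bar z'}|\ll B^{1-c}$. By Parseval's identity, for given $y_0$ and $\pi$ the inequality \eqref{Bias} holds for at most $64\delta^{-2}N\pi/|\mathcal Q|\le B^{2c}$ classes $\rho\bmod\bar\pi$. Since $\log\Pi\gg B$, the number of signatures is at most $O(Q^2)\,2^{|\mathcal P|}B^{2ch}\le\Pi^{3c}$.

If $|\widehat{w_0}(\zeta)|\ge\delta$, then $\zeta u(z)$ is biased for a proportion at least $\delta/2$ of $z\in\mathcal R$. Let $z,z'\in\mathcal R$ be independent and uniform. By Cauchy--Schwarz, with probability at least $\delta((\delta/2)^2\Pi^{-3c}-\Pi^{-1})$ we have $z\neq z'$ and the points $\zeta u(z),\zeta u(z')$ have the same signature. Now fix the best $z\neq z'$, and the best of the at most $2^{|\mathcal P|}$ values of $g$. The probability that remains is at least $\Pi^{-5c}$.
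\end{proof}

A \emph{pool} of shape $(A,J)$ is an $A\times J$ array of products of $W$-primes whose norms are squarefree and pairwise coprime. Its \emph{members} are the $2AJ$ entries and their conjugates, and they are pairwise coprime. Its \emph{random word} is the product of one uniform member from each row, chosen independently. We say that $\rho\in\OO$ has \emph{coverage} $\gamma$ if it is divisible by a proportion at least $\gamma$ of the members.

\begin{lemma}\label{Lift}
Let $w$ be the random word of a pool of shape $(A,J)$. Suppose that always $Nw\le H$ and $C|u(w)|\le C'\le2$. Let $y\in V$. Let $\mathcal E$ be a set of words, of probability at least $\epsilon>1/(2J)$, on which
\[
yu(w)=\rho_w+\tau_w,\qquad\rho_w\in\OO,\quad|\tau_w|\le C .
\]
Suppose that there is a $w_*\in\mathcal E$ such that every $\rho_w$ has a common divisor with $\rho_{w_*}$ of norm greater than $16H^2$. Then $y\in\rho+\Ball(C')$ for some $\rho\in\OO$ of coverage $\epsilon^{1/A}$.
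\end{lemma}

\begin{proof}
Let $w\in\mathcal E$, let $g$ be the common divisor, and put
\[
x=\frac{\rho_w}{u(w)}-\frac{\rho_{w_*}}{u(w_*)}=\frac{\tau_{w_*}}{u(w_*)}-\frac{\tau_w}{u(w)} .
\]
Then $xww_*\in g\OO$ and $|N(xww_*)|\le16H^2$, so $x=0$. Thus $\rho=\rho_w/u(w)$ is independent of $w\in\mathcal E$, and $|y-\rho|\le C'$.

Let $\gamma_i$ be the proportion of the members of row $i$ that occur in words of $\mathcal E$. Then $\prod_i\gamma_i\ge\epsilon$, so at least two members occur in each row. Hence no prime ideal contains all $w\in\mathcal E$. Since $\rho w=\rho_w\bar w\in\OO$, it follows that $\rho\in\OO$. As $w$ and $\bar w$ are coprime, $\bar w\mid\rho$ for every $w\in\mathcal E$. So $\rho$ has coverage $\frac1A\sum_i\gamma_i\ge\epsilon^{1/A}$.
\end{proof}

\begin{remark}\label{Star}
Common divisors arise as follows. Suppose that, on a set of words of probability at least $\epsilon_0$, the $\rho_w$ have coverage $\gamma$ in some other pool. By Cauchy--Schwarz, two independent such $\rho_w$ share on average a proportion at least $\gamma^2$ of its members. So there are a $w_*$ and a set $\mathcal E\ni w_*$ of probability at least $\epsilon_0\gamma^2/2$ on which $\rho_w$ and $\rho_{w_*}$ share a proportion at least $\gamma^2/2$.
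\end{remark}

\begin{proof}[Proof of Theorem \ref{SpecialMeasure}]
Let $E=\lceil\Pi^{1/100}\rceil$, which is large when $B$ is. For $k\ge1$ put
\[
Y_k=E^{30\cdot2^{k-1}},\qquad J_k=k^2E^4,\qquad\epsilon_k=\frac1{4k^2E}.
\]
Put $A_1=1$ and $\gamma_1=\epsilon_1$, and for $k\ge2$ put $A_k=kE$ and $\gamma_k=\frac12$. Choose $\mathcal R$ so that its norms avoid the intervals $[\sqrt{Y_k}/2,\sqrt{Y_k}]$ and have reciprocal sum at most $\eta/2$.

By (F2) there are $\gg\sqrt{Y_k}/\log Y_k$ $W$-primes $\pi$ with distinct norms in $[\sqrt{Y_k}/2,\sqrt{Y_k}]$ and $|u(\pi)-1|\le\frac12$. Order them by $u(\pi)$, pair off neighbors $\pi,\pi'$, and form the products $z=\pi\bar\pi'$. At least $Y_k^{1/3}$ of these products have $|u(z)-1|\le Y_k^{-1/3}$, and all have $Nz\in[Y_k/4,Y_k]$. Since $A_kJ_k\le Y_k^{1/6}$, we can give each position of an $A_k\times J_k$ array its own list of $Y_k^{1/6}$ such products. The pool of level $k$ is formed by choosing from each list uniformly and independently. Let $w_k$ be its random word.

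Choose $A$ with $(16E)^{-1/A}\ge1-\eta/2$, and let $J_0=9E$. For large $l$ put
\[
U=Y_l^{A_lJ_l},\qquad Y=U^{1/(25A)},\qquad w'=w_0w_1\cdots w_l .
\]
Let $M$ be the product of the norms of all elements of $\mathcal P,\mathcal Q,\mathcal R$ and of all entries of the pools of levels $1,\dots,l$. For large $l$, its prime factors are less than $Y$ and $M\le U^3=Y^{75A}$. Moreover
\[
\sum_qq^{1/12}\,\PP(q\mid M)^2\ll\prod_k\big(1+3Y_k^{-1/12}\big)^{A_kJ_k}<\infty .
\]
The sums $\sum_kA_kJ_kY_k^{-1/2}$, $\sum_kA_kY_k^{-1/3}$ and $\sum_{\pi\in\mathcal P\cup\mathcal Q}1/N\pi$ tend to $0$ as $B\to\infty$. This proves (i) and (ii).

For (iii), fix the pools. Regard the given array as a pool of level $l+1$, with random word $w_{l+1}$, and suppose that $|\widehat w(y)|\ge\eta=2\delta$. Then $\zeta=yu(w_1\cdots w_{l+1})$ satisfies the hypothesis of Lemma \ref{Seed}, which provides $\lambda$ and $g$. Put
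\[
y_k=\lambda y\,u(w_{k+1}\cdots w_{l+1}),\qquad C_k=\prod_{1\le i\le k}\max|u(w_i)|\le2 .
\]
Let $\mathcal E_0$ be the event that $y_0\in g\OO+\Ball(1)$, so that $\PP(\mathcal E_0)\ge1/E$. For $1\le k\le l$, let $\mathcal E_k$ be the event that $y_k\in\rho+\Ball(C_k)$ for some $\rho$ of coverage $\gamma_k$ at level $k$.

We claim that $\mathcal E_k$ holds whenever the probability of $\mathcal E_{k-1}$ given $w_{k+1},\dots,w_{l+1}$ is at least $\epsilon_k$. Note that $y_{k-1}=y_ku(w_k)$. For $k=1$ the claim is Lemma \ref{Lift}, because $Ng\ge\Pi>16Y_1^2$. For $k\ge2$, Remark \ref{Star} gives a set of words of probability at least $\epsilon=\epsilon_k\gamma_{k-1}^2/2\ge1/(128k^2E^3)$. On this set there are common divisors of norm at least
\[
(Y_{k-1}/4)^{\gamma_{k-1}^2A_{k-1}J_{k-1}}\ge(Y_{k-1}/4)^{(k-1)^2E^2/16}>16\,Y_k^{2A_k}.
\]
Since $\epsilon>1/(2J_k)$ and $\epsilon^{1/A_k}\ge\frac12$, Lemma \ref{Lift} proves the claim.

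It follows that $\PP(\mathcal E_k)\ge\PP(\mathcal E_{k-1})-\epsilon_k$, and so $\PP(\mathcal E_l)\ge1/(2E)$. We apply Remark \ref{Star} and Lemma \ref{Lift} once more, to $\lambda y$ and $w_{l+1}$. Now $\epsilon=1/(16E)>1/(2J)$, and the common divisors have norm at least
\[
(Y_l/4)^{A_lJ_l/4}\ge U^{1/5}>16\,(Y^{2A})^2 .
\]
Thus $\lambda y\in\rho+\Ball(2)$, where $\rho$ has coverage $1-\eta/2$ in the given array. At least $(1-\eta)AJ$ entries divide $\rho$ together with their conjugates, so the product of their norms divides $\rho$.
\end{proof}

\end{document}
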